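\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Conical singularities of dead cores]{Conical singularities in obstacle and dead-core problems for the singular $p$-Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35R35, 35J92, 35B53, 35B65}
\keywords{$p$-obstacle problem, dead cores, singular cones, convexity of blow-ups, Liouville type results}

\begin{abstract}
We study the free boundary of non-negative solutions to $\Delta_pu=u^q\chi_{\{u>0\}}$, where $0\le q<p-1$. For $p=2$, blow-ups are convex and the free boundary is smooth wherever the zero set has positive density. We prove that both statements are false for every $1<p<2$. In the $p$-obstacle problem ($q=0$) they fail in all dimensions $N\ge4$, and for $q>0$ they fail above an explicit dimension. The counterexamples are homogeneous and invariant under $O(k)\times O(l)$. A Liouville type theorem shows that such cones exist if and only if $p<2$ and $\max\{k,l\}>2+\frac{p^2q}{(2-p)(p-1-q)}$. As an application, we construct entire solutions with a disconnected dead core.
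\end{abstract}

\maketitle

\section{Introduction}

Diffusion equations with strong absorption have long served as models for a reactant consumed inside a catalyst (cf. \cite{Diaz}). Their steady states solve
\begin{equation}\label{eq}
\Delta_pu=u^q\chi_{\{u>0\}},\qquad u\ge0\quad\text{in }\Omega\subset\R^N,
\end{equation}
where $1<p<\infty$ and $0\le q<p-1$. The reactant may be exhausted on a whole region $\{u=0\}$, the \textit{dead core}. The case $q=0$ is the \textit{$p$-obstacle problem}. Solutions leave the free boundary $\partial\{u>0\}$ at the rate
$$\beta:=\frac{p}{p-1-q}.$$
The local shape of the dead core at a free boundary point $X_0$ is therefore described by the \textit{blow-ups}, that is, the limits of $\rho^{-\beta}u(X_0+\rho X)$ as $\rho\to0$.

For $p=2$ and $q=0$, Caffarelli \cite{C77,C98} proved that all blow-ups are convex. He deduced that the free boundary is $C^1$ near each point at which the dead core has positive density. Alt and Phillips \cite{AP} extended this theory to $0<q<1$. The entire solutions of the classical obstacle problem were classified in \cite{EFW}.

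Much less is known for $p\neq2$. Optimal growth and porosity of the free boundary were obtained in \cite{KKPS} for $q=0$ and in \cite{dSS} for $q>0$. Parabolic versions are due to da Silva, Ochoa and Silva \cite{dSOS}. Estimates of the Hausdorff measure may be found in \cite{LS,CLR}. To the best of our knowledge, the central question has remained open (compare \cite{LS,FKR}):
\begin{quote}
\textit{Are blow-ups in the $p$-obstacle problem convex, and is the free boundary regular where the dead core has positive density?}
\end{quote}
We answer both parts in the negative, throughout the singular range $1<p<2$.

Write $X=(x,y)\in\R^k\times\R^l$, with $k,l\ge1$ and $N=k+l$. By an \textit{invariant cone} we mean a solution to \eqref{eq} in $\R^N$ which is homogeneous of degree $\beta$ and depends only on $|x|$ and $|y|$. For $p<2$ set
$$k_\ast:=2+\frac{p^2q}{(2-p)(p-1-q)}.$$

\begin{theorem}[{\bf Singular cones}]\label{ThmA}
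Let $1<p<2$, $0\le q<p-1$, $k>k_\ast$ and $l\geq1$. There exists an invariant cone $U$ such that
$$\{U=0\}=\{|x|^2\le a|y|^2\}\qquad\text{for some}\quad 0<a\le\frac{k-k_\ast}{l+p-2}.$$
\end{theorem}

The energy associated with \eqref{eq} is convex, so $U$ is the unique minimizer for its own boundary values.

\begin{corollary}[{\bf Failure of convexity and regularity}]\label{CorB}
Let $1<p<2$, $0\le q<p-1$ and $N\ge N_\ast:=\lfloor k_\ast\rfloor+2$. There are a solution to \eqref{eq} in $\R^N$ and a subspace of dimension $N-N_\ast$, contained in its free boundary, at each point of which:
\begin{enumerate}
\item the dead core has positive density;
\item the blow-up is unique and is not convex;
\item the free boundary is not locally the graph of a continuous function.
\end{enumerate}
For the $p$-obstacle problem, $N_\ast=4$ for every $1<p<2$.
\end{corollary}

Our second result shows that the assumptions of Theorem \ref{ThmA} are sharp.

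\begin{theorem}[{\bf Liouville type theorem}]\label{ThmC}
Let $0\le q<p-1$. Suppose that $p\ge2$, or that $p<2$ and $\max\{k,l\}\le k_\ast$. If an invariant cone vanishes at a point $(x,y)$ with $x\ne0$ and $y\ne0$, then it vanishes identically.
\end{theorem}

Let us explain heuristically the role of $p=2$, taking $q=0$ and $p$ close to $2$. The linearization of \eqref{eq} about the cylindrical solution $c|x|^\beta$ has a quadratic solution $c'|x|^2-|y|^2$, which opens a dead core around the axis. If $p>2$, then $\beta<2$ and this perturbation fades under blow-up. If $p<2$ it grows, and it may be balanced by the dead core that it creates.

The cones also generate entire solutions with no counterpart in the classical theory.

\begin{theorem}[{\bf Disconnected dead cores}]\label{ThmD}
Under the assumptions of Corollary \ref{CorB}, there is a solution $W\le C(1+|X|)^\beta$ in $\R^N$ which is positive on a hyperplane and vanishes on a ball on each side of it.
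\end{theorem}

One step of our construction resembles the geometric tangential analysis of \cite{dSOS}, which goes back to \cite{KKPS} and gives the growth estimate in Lemma \ref{growth}. There one rescales at the intrinsic rate so that part of the equation disappears, and then uses the rigidity of the limiting problem. Here, blowing up a thin conical dead core at the scale of its opening removes the variable $y$, and the limiting problem detects $k_\ast$. To pass from thin cones to arbitrary ones we use an exact identity for the ratio of the rotational curvatures of the level sets (Lemma \ref{identity}). It yields both existence and non-existence.

The closest earlier examples are of two kinds. Figalli, Krummel and Ros-Oton \cite{FKR} found corners in the problem $\min\{-\Delta_pu,u-\varphi\}=0$ at critical points of a quadratic obstacle $\varphi$. For $p\ne2$ that problem is not equivalent to \eqref{eq}, and it has a different scaling. For $p=2$, singular minimizing cones are known for non-convex energies: see De Silva and Jerison \cite{DJ} for the Bernoulli problem, and Savin and Yu \cite{SY} for negative $q$. Axially symmetric homogeneous $p$-harmonic functions were recently constructed in \cite{KS}. The proof of Theorem \ref{ThmD} borrows the one-sided perturbation of Hardt and Simon \cite{HS}.

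We stress that Theorem \ref{ThmC} concerns invariant cones only. We do not decide the question above for general solutions when $p>2$ or $N<N_\ast$.

The paper is organized as follows. Section \ref{S2} collects the basic tools. Section \ref{S3} contains the curvature identity. Theorem \ref{ThmA} and Corollary \ref{CorB} are proved in Section \ref{S4}, and Theorems \ref{ThmC} and \ref{ThmD} in Section \ref{S5}.

\section{Preliminaries}\label{S2}

Throughout the paper we set
$$\sigma:=q\beta,\qquad\delta:=2-p,$$
so that $(p-1)(\beta-1)=\sigma+1$ and $(p-1)(\beta-2)=\sigma+\delta$. We write $F(t)=t^q$ for $t>0$, and $F(0)=0$.

\begin{definition}[{\bf Solutions}]
A non-negative continuous function $u\in W^{1,p}_{\rm loc}$ is a solution to \eqref{eq} if $\Delta_pu=F(u)$ in the sense of distributions. It is a subsolution if $\Delta_pu\ge F(u)$, and a supersolution if $\Delta_pu\le F(u)$.
\end{definition}

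We shall use the following known facts.
\begin{enumerate}
\item[(F1)] Bounds on $u$ and $\Delta_pu$ give interior $C^{1,\alpha}$ bounds \cite{DB,T}. By Schauder theory, a solution is smooth where $u>0$ and $\nabla u\ne0$. By Euler's identity, this covers the whole positivity set of a homogeneous solution.
\item[(F2)] If $\Delta_pu$ is locally bounded, then $|\nabla u|^{p-2}\nabla u\in W^{1,2}_{\rm loc}$ \cite{CM}. Thus $\Delta_pu=0$ a.e. on $\{\nabla u=0\}$. Together with (F1), this shows that a locally bounded sequence of solutions has a subsequence converging in $C^1_{\rm loc}$ to a solution, even when $q=0$.
\item[(F3)] The Dirichlet problem in a ball, with non-negative $C^1$ data, has a solution continuous up to the boundary. It minimizes $\int\frac1p|\nabla u|^p+\frac1{q+1}u_+^{q+1}$ (cf. \cite{Diaz,KKPS}).
\item[(F4)] In a ball, a subsolution which lies below a supersolution on the boundary does so inside. This follows by testing with the positive part of their difference, since $F$ is non-decreasing.
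\end{enumerate}
We also recall that a continuous, piecewise $C^1$ vector field produces no singular divergence on finitely many smooth submanifolds of positive codimension. Hence solutions, or subsolutions, may be glued in a $C^1$ fashion along such sets.

The next estimates are known \cite{KKPS,dSS}. We include the short argument, which is the stationary form of the one in \cite{dSOS}.

\begin{lemma}[{\bf Growth and non-degeneracy}]\label{growth}
Let $u$ be a solution near $\overline{B_{\rho_0}(X_0)}$, and set $\mathcal S_\rho:=\sup_{B_\rho(X_0)}u$ for $0<\rho\le\rho_0$. There are $c_0,C>0$, depending only on $N,p,q$, such that:
\begin{enumerate}
\item if $u(X_0)=0$, then $\mathcal S_\rho\le C(1+\rho_0^{-\beta}\mathcal S_{\rho_0})\rho^\beta$;
\item if $u(X_0)>0$, then $\mathcal S_\rho\ge c_0\rho^\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1) it suffices to iterate the inequality $\mathcal S_{\rho/2}\le\max\{C\rho^\beta,2^{-\beta}\mathcal S_\rho\}$. Suppose that it fails with $C=j$ for some $u_j,X_j,\rho_j$. Divide $u_j(X_j+\rho_j\,\cdot)$ by its supremum over $B_{1/2}$, and call the result $w_j$. Then $w_j(0)=0$, $\sup_{B_{1/2}}w_j=1$, and in $B_1$
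$$0\le w_j\le2^\beta,\qquad0\le\Delta_pw_j\le2^\sigma j^{-(p-1-q)}.$$
By (F1), a subsequence converges to a non-negative $p$-harmonic function which vanishes at the origin but not identically. This contradicts the strong minimum principle.

For (2), compare $u$ with the solution $c_0|X-X_0|^\beta$, where $(c_0\beta)^{p-1}(N+\sigma)=c_0^q$.
\end{proof}

\section{A curvature identity}\label{S3}

Let $r=|x|$, $s=|y|$ and $\tau=\log(r/s)$. Primes denote derivatives in $\tau$. Consider $u=s^\beta f(\tau)$ on an interval where $f$ is smooth and $f'>\beta f>0$. Define
\begin{equation}\label{zm}
z:=1-\frac{\beta f}{f'}\in(0,1),\qquad m:=e^{2\tau}z=-\frac{u_s/s}{u_r/r},\qquad\omega:=\frac{m'}m=\frac{z'}z+2.
\end{equation}
When $k,l\ge2$, the number $-m$ is the ratio of the two rotational principal curvatures of the level set of $u$. We also set
$$P:=\frac z{1-z},\qquad R:=\frac{mz}{1+mz},\qquad S:=\frac m{1+m},$$
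$$D:=P+S-\delta(P+R),\qquad E:=D\omega.$$
Since $R\le S$ and $\delta<1$, we have $D>0$. Directly from the definitions,
\begin{equation}\label{PRS}
P'=P(1+P)(\omega-2),\qquad R'=2R(1-R)(\omega-1),\qquad S'=S(1-S)\omega.
\end{equation}
Moreover $(P+R)(1-S)=P(1-R)$, which is equivalent to
\begin{equation}\label{alg}
P(1+P)=(P+R)(1-S+P).
\end{equation}
Finally, let
\begin{align}
H&:=(1+m)\,e^{-p\tau}(f')^{p-1}(1+mz)^{\frac{p-2}2},\label{H}\\
G&:=k+\sigma-(N+\sigma)S+(\sigma+\delta)P+\delta R+E.\label{G}
\end{align}

\begin{lemma}\label{reduction}
There holds
\begin{equation}\label{flux}
s^{-\sigma}\Delta_pu=H'+\big(k-(N+\sigma)S\big)H=GH.
\end{equation}
A positive multiple of $u$ solves \eqref{eq} if and only if $G>0$ and
\begin{equation}\label{Gprime}
G'=-G\big(E+\delta(P+R)\big).
\end{equation}
\end{lemma}

\begin{proof}
We have $ru_r=s^\beta f'$ and $(u_s/u_r)^2=mz$. Hence, with $Y=H/(1+m)$,
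$$|\nabla u|^{p-2}\nabla u=s^\sigma\,(Yx,\,-mYy).$$
The divergence of this field is $s^\sigma[kY+Y'-(l+\sigma)mY+(mY)']$. This gives the first equality in \eqref{flux}.

Next, $f'/f=\beta(1+P)$, and therefore $f''/f'=\beta(1+P)+P(\omega-2)$. Differentiating \eqref{H},
\begin{align*}
\frac{H'}H&=S\omega-p+(p-1)\big(\beta(1+P)+P(\omega-2)\big)-\delta R(\omega-1)\\
&=\sigma+(\sigma+\delta)P+\delta R+E.
\end{align*}
This gives the second equality.

As $q\ne p-1$, a positive multiple of $u$ is a solution exactly when $GH/f^q$ is a positive constant. Since $(f^q)'/f^q=\sigma(1+P)$, this amounts to $G>0$ and \eqref{Gprime}.
\end{proof}

We now regard \eqref{G} as the definition of $E$, and put $T=e^{2\tau}$ and $m=Tz$. Equation \eqref{eq} becomes the autonomous system
\begin{equation}\label{sys}
T'=2T,\qquad z'=\frac E{D/z}-2z,\qquad G'=-G\big(E+\delta(P+R)\big).
\end{equation}
The function
$$\frac Dz=\frac{p-1}{1-z}-\frac{\delta m}{1+mz}+\frac T{1+m}$$
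is positive also at $z=0$. Thus \eqref{sys} is smooth in a neighbourhood of
$$\mathcal U:=\{T\ge0,\ 0\le z<1,\ G>0\}.$$
Conversely, an orbit with $T>0$ and $0<z<1$ determines a solution to \eqref{eq}. Indeed, we shift time so that $T=e^{2\tau}$, integrate $f'=\beta(1+P)f$, and normalize $f$ according to Lemma \ref{reduction}.

The invariant plane $\{T=0\}$ will be our limiting problem. On it $m=R=S=0$. With $\omega:=E/D$, the relations \eqref{PRS} and \eqref{alg} remain valid there.

\begin{lemma}[{\bf Curvature identity}]\label{identity}
Let $\Lambda:=\delta(k-2)-p\sigma$. Along every orbit in $\mathcal U\cap\{z>0\}$,
\begin{equation}\label{main}
E'=bE+(P+R)\,\Theta,
\end{equation}
where
\begin{align*}
\Theta&:=-\Lambda(1-S)+\delta\big[(l+2)S-(2+\delta)R\big]+p(\sigma+\delta)P,\\
b&:=-G-\delta(P+R)+\frac{(N+\sigma)S(1-S)-(\sigma+\delta)P(1+P)-2\delta R(1-R)}D.
\end{align*}
\end{lemma}

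\begin{proof}
Differentiate \eqref{G}, and use \eqref{PRS} and \eqref{Gprime}. Collecting the multiples of $E=D\omega$, we get
$$E'-bE=-\delta(P+R)(G-E)+2\sigma P(1+P)+2\delta\big[P(1+P)+R(1-R)\big].$$
The last bracket equals $(P+R)(1+P-R)$. By \eqref{alg} and \eqref{G}, the right-hand side divided by $P+R$ is
$$-\delta\big[(k+\sigma)(1-S)-lS+(\sigma+\delta)P+\delta R\big]+2\sigma(1-S+P)+2\delta(1+P-R).$$
Since $2-\delta=p$, this is $\Theta$.
\end{proof}

When $p<2$ we have $0<\delta<1$ and $\Lambda=\delta(k-k_\ast)$. Using $R\le S=m(1-S)$, we find
\begin{equation}\label{Theta}
\Theta\ge\delta(1-S)\big[(l+p-2)\,m-(k-k_\ast)\big].
\end{equation}

\section{Singular cones and their consequences}\label{S4}

In this section $1<p<2$ and $k>k_\ast$, so that $\Lambda>0$ and $k>2$. We first construct the solution which leaves the cone $\{|x|^2=a|y|^2\}$ with zero value and zero gradient.

\begin{lemma}\label{start}
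For each $a\ge0$ there is an orbit $\mathcal O_a$ of \eqref{sys} in $\mathcal U\cap\{z>0\}$, with maximal interval $(\tau_0,\tau_1)$ and $\tau_0$ finite, such that:
\begin{enumerate}
\item As $\tau\downarrow\tau_0$, we have $z\to1$, $m\to a$ and $\omega\to1$. The function $1/P$ extends analytically across $\tau_0$, where it has value $0$ and derivative $1$.
\item For $a$ in a bounded set and $\epsilon_0>0$ small, the first point of $\mathcal O_a$ at which $1/P=\epsilon_0$ depends continuously on $a$.
\item If $a>0$ and $\tau_1<\infty$, then $\mathcal O_a$ crosses $\{z=0\}$ transversally at time $\tau_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the variables $\epsilon=1/P$, $m$ and $\Gamma=\epsilon G$. By \eqref{G},
$$\omega=\frac{\Gamma-\sigma-\delta-\epsilon\,[k+\sigma-(N+\sigma)S+\delta R]}{p-1+\epsilon(S-\delta R)}.$$
This rational function equals $1$ when $\epsilon=0$ and $\Gamma=\sigma+1$. The system reads $\epsilon'=(1+\epsilon)(2-\omega)$, $m'=m\omega$, and
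$$\epsilon\,\Gamma'=\Gamma\big[(1+\epsilon)(2-\omega)-\delta(1+\epsilon R)-(p-1+\epsilon(S-\delta R))\omega\big].$$
At $\epsilon=0$ the bracket equals $p(1-\omega)$. Put $\gamma=\Gamma-\sigma-1$ and $\kappa=p(\sigma+1)/(p-1)$. With $\epsilon$ as independent variable, we obtain a system of Briot--Bouquet type:
$$\frac{dm}{d\epsilon}=mA_1,\qquad\epsilon\frac{d\gamma}{d\epsilon}=-\kappa\gamma+\epsilon A_2+\gamma^2A_3.$$
Here the $A_i(\epsilon,m,\gamma)$ are holomorphic near $(0,a,0)$, with uniform bounds for bounded $a\geq0$. We solve it in the integral form
$$m(\epsilon)=a+\epsilon\int_0^1(mA_1)(t\epsilon)\,dt,\qquad\gamma(\epsilon)=\int_0^1t^{\kappa-1}\big[t\epsilon A_2(t\epsilon)+(\gamma^2A_3)(t\epsilon)\big]\,dt.$$
Consider holomorphic pairs $(m-a,\gamma)$ on $\{|\epsilon|<\epsilon_1\}$ which vanish at $0$, are real for real $\epsilon$, and are bounded by $\eta$. Choose first $\eta$ and then $\epsilon_1$ small. The right-hand sides define a contraction of this set, depending continuously on $a$. Its fixed point, together with $d\tau=d\epsilon/((1+\epsilon)(2-\omega))$, gives (1) and (2).

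For (3), let $f$ be the profile determined by $\mathcal O_a$, and fix $\bar\tau\in(\tau_0,\tau_1)$. On $[\bar\tau,\tau_1)$ the function $H$ is comparable to $(f')^{p-1}$, and $f(\bar\tau)\le f\le f'$. Since $q<p-1$, \eqref{flux} gives $H'\le C(1+H)$. Hence $f$, $f'$ and $H$ stay between positive constants. So do $1-z=\beta f/f'$ and $G=f^q/H$.

The orbit thus remains in a compact subset of $\mathcal U$, and maximality forces $z(\tau_1)=0$. At that point $z'=(G-k-\sigma)/(p-1+T)$. This is not zero, because the line $\{z=0,\ G=k+\sigma\}$ is invariant.
\end{proof}

Next we treat thin cones. The orbit $\mathcal O_0$ is their blow-up at the scale of the opening. It represents the radial solution in $\R^k$ whose dead core is a ball.

\begin{lemma}[{\bf Thin cones}]\label{thin}
If $a>0$ is small enough, then $m$ is bounded along $\mathcal O_a$.
\end{lemma}

\begin{proof}
Since $\Lambda>0$, there is $\eta_0\in(0,1)$ such that $\Theta<0$ whenever $m,z\le\eta_0$. Consider the relatively open set
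$$\mathcal T:=\{(T,z,G)\in\mathcal U:\ m<\eta_0,\ 0<z<\eta_0,\ \omega<0\}.$$
An orbit which enters $\mathcal T$ stays there as long as $z>0$. Indeed, $m$ and $z$ do not increase in $\mathcal T$. At a first zero of $\omega$ we would have $E=0$ and $E'\ge0$, contrary to \eqref{main}. By Lemma \ref{start}(2) and continuous dependence, it suffices to show that $\mathcal O_0$ enters $\mathcal T$.

On $\mathcal O_0$ we have $m=R=S=0$. Write $K=p-1$ and $\lambda=\sigma+\delta>0$. Then $E=KP\omega$ and $G=k+\sigma+\lambda P+KP\omega$. Substituting in \eqref{main} and dividing by $P$, we obtain
\begin{equation}\label{ric}
K\omega'=-K\omega^2-\big[K(k+\sigma-2)+\lambda\big]\omega-\Lambda+pP(1-\omega)(K\omega+\lambda).
\end{equation}
Thus $\omega'<0$ wherever $\omega\ge1$. As $\omega\to1$ at $\tau_0$, it follows that $\omega\le1$ throughout, and so $z'\le-z$. There are two possibilities.

\textit{Case $\tau_1<\infty$.} The equation $G'=G(k+\sigma+\sigma P-G)$ keeps $G$ between positive constants near $\tau_1$. Hence $z\to0$ as $\tau\to\tau_1$. Then $\omega=2+(\log z)'$ is unbounded below near $\tau_1$, and the orbit enters $\mathcal T$.

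\textit{Case $\tau_1=\infty$.} Now $z\to0$ and $P\to0$. For large $\tau$, \eqref{ric} gives $K\omega'\le-\Lambda/2$ wherever $0\le\omega\le1$. Hence $\omega$ is eventually negative, and again the orbit enters $\mathcal T$.
\end{proof}

\begin{lemma}[{\bf A priori bound}]\label{bound}
If $a>0$ and $\tau_1<\infty$, then
$$a<\sup_{\mathcal O_a}m\le M:=\frac{k-k_\ast}{l+p-2}.$$
\end{lemma}

\begin{proof}
By Lemma \ref{start}, $m$ initially increases from $a$, and it tends to $0$ at $\tau_1$. So it has an interior maximum. There $E=0$ and $E'=D\omega'\le0$. By \eqref{main} we get $\Theta\le0$, and \eqref{Theta} yields $m\le M$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{ThmA}}]
We claim that, for some $a\in(0,M]$, the orbit $\mathcal O_a$ has $\tau_1=\infty$ and bounded $m$. Let
$$\mathcal A:=\{a>0:\ \tau_1<\infty\}.$$
If $\mathcal A$ is empty, the claim follows from Lemma \ref{thin}. Otherwise $\mathcal A$ is open by Lemma \ref{start}, and it is contained in $(0,M)$ by Lemma \ref{bound}. Hence $a:=\sup\mathcal A$ lies in $(0,M]\setminus\mathcal A$. Every compact arc of $\mathcal O_a$ is a limit of arcs of orbits with parameters in $\mathcal A$. Therefore $m\le M$ on $\mathcal O_a$, and the claim is proved.

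Fix such an $a$, normalize $e^{2\tau_0}=a$, and let $f$ be the corresponding profile. Define
$$U:=s^\beta f(\tau)\quad\text{if }r^2>as^2>0,\qquad U:=0\quad\text{if }r^2\le as^2.$$
It remains to examine the two ends of the orbit.

Near $\tau_0$ we use $f'/f=\beta(1+P)$ and Lemma \ref{start}(1). They show that $f^{1/\beta}$ equals $\tau-\tau_0$ times a positive analytic function. As $\beta>1$, the function $U$ is $C^1$ across $\{r^2=as^2\}\setminus\{0\}$.

As $\tau\to\infty$ we have $z=me^{-2\tau}=O(e^{-2\tau})$. Thus $P$ is integrable at infinity, and $e^{-\beta\tau}f$ has a finite positive limit. Consequently $U=r^\beta e^{-\beta\tau}f$ extends continuously, with positive values, to $\{y=0,\ x\ne0\}$. The formulas
$$U_r=\frac{\beta U}{r(1-z)},\qquad U_s=-m\,\frac sr\,U_r$$
show that $\nabla U$ extends continuously as well.

By homogeneity, $U\in C^1(\R^N)$. It solves \eqref{eq} classically away from $\{r^2=as^2\}\cup\{y=0\}$. By the gluing remark in Section \ref{S2}, it is a solution in $\R^N$.
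\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{CorB}}]
Take $k=\lfloor k_\ast\rfloor+1$ and $l=1$. Extend $U$ to $\R^N$ independently of the remaining $N-N_\ast$ variables. At each point of $\{x=0,\ y=0\}$, this solution coincides with all of its rescalings. Its dead core $\{|x|^2\le ay^2\}$ has positive density there and is not convex. Hence $U$ is not convex. Finally, the complement of the free boundary has three components, and each of them meets every neighbourhood of such a point. A continuous graph locally separates space into only two.
\end{proof}

\section{Global analysis}\label{S5}

\textbf{A Liouville type theorem.} We first show that every invariant cone leaves its free boundary like the orbits of Lemma \ref{start}. Here $p\in(1,\infty)$ is arbitrary.

\begin{lemma}\label{detach}
Let $u=s^\beta f(\tau)$ be an invariant cone. Suppose that $f(\tau_0)=0$ and that $f>0$ immediately to the right of $\tau_0$. Then $f'>\beta f$ immediately to the right of $\tau_0$, and
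$$P\to\infty,\qquad G/P\to\sigma+1\qquad\text{as }\tau\downarrow\tau_0.$$
\end{lemma}

\begin{proof}
Choose $X_0$ with $s=1$ and $\tau=\tau_0$, and let $e=\nabla\tau(X_0)\ne0$. By Lemma \ref{growth}(1) and (F2), the functions $\rho^{-\beta}u(X_0+\rho X)$ subconverge in $C^1_{\rm loc}$ as $\rho\to0$. Each limit is a solution of the form $\phi(e\cdot X)$, with $\phi(0)=\phi'(0)=0$ and
$$|e|^p\big(|\phi'|^{p-2}\phi'\big)'=F(\phi).$$
In particular, $\phi$ is convex. By Lemma \ref{growth}(2), it cannot vanish on a subinterval of $(0,\infty)$. So $\phi>0$ on $(0,\infty)$. Multiplying the equation by $\phi'$ and integrating, we find $\phi(t)=At^\beta$ for $t\geq0$, where $A>0$ does not depend on the subsequence.

Therefore, with $t=\tau-\tau_0\downarrow0$,
$$f\sim At^\beta,\qquad f'\sim A\beta t^{\beta-1},\qquad P\sim1/t,\qquad H=O(t^{\sigma+1}).$$
By \eqref{flux}, $H'=f^q+O(H)$. Hence $H\sim A^qt^{\sigma+1}/(\sigma+1)$, and $G=f^q/H\sim(\sigma+1)/t$.
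\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{ThmC}}]
Suppose that $u=s^\beta f(\tau)$ is not identically zero and that $f$ has a zero. Some component of $\{f>0\}$ then has a finite endpoint $\tau_0$. Our assumptions are symmetric in $k$ and $l$. After exchanging $x$ and $y$ if necessary, $\tau_0$ is a left endpoint. Let $(\tau_0,\tau_1)$ be the maximal interval on which $f'>\beta f>0$.

We shall find a function $J$ on this interval such that
\begin{equation}\label{J}
0<J\le E,\qquad J'\ge\tilde b\,J,
\end{equation}
with $\tilde b$ continuous.

\textit{Case $p<2$ and $k\le k_\ast$.} Take $J=E$ and $\tilde b=b$. The differential inequality follows from \eqref{main} and \eqref{Theta}. By Lemma \ref{detach} and \eqref{G}, $E/P\to p-1$ at $\tau_0$. Hence $J$ is positive initially, and so it stays positive.

\textit{Case $p\ge2$.} Now $\delta\le0$. Take
$$J:=E+\delta(P+R)=G-k-\sigma+(N+\sigma)S-\sigma P.$$
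Then $\omega=J/D+\omega_0$, where $\omega_0:=-\delta(P+R)/D\in[0,1)$. By \eqref{PRS} and \eqref{Gprime},
$$J'=\tilde bJ+(N+\sigma)S(1-S)\omega_0+\sigma P(1+P)(2-\omega_0)\ge\tilde bJ,$$
with
$$\tilde b:=-G+\frac{(N+\sigma)S(1-S)-\sigma P(1+P)}D.$$
Since $J/P\to1$ at $\tau_0$, we obtain \eqref{J} again.

In both cases $\omega>0$, so $m$ is increasing. If $\tau_1$ were finite, then $f$ and $z=me^{-2\tau}$ would be positive at $\tau_1$, against maximality. Hence $\tau_1=\infty$.

As $e^{-\beta\tau}f$ is increasing, $u$ is positive on $\{y=0,\ x\ne0\}$. By (F1) it is smooth there. Let $\varphi(s)$ be the value of $u$ at $r=1$. It extends to a smooth even function near $s=0$. Hence
$$m=-\frac{\varphi_s}{s\,(\beta\varphi-s\varphi_s)}$$
is a smooth function of $s=e^{-\tau}$ up to $s=0$.

Consequently, as $\tau\to\infty$, $m$ has a finite positive limit, while $\omega,P,R\to0$. Let $S_\infty>0$ be the limit of $S$. Then $E\to0$, $D\to S_\infty$ and $G\to k+\sigma-(N+\sigma)S_\infty$. In both cases,
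$$\tilde b\to-k-\sigma+(N+\sigma)S_\infty+(N+\sigma)(1-S_\infty)=l>0.$$
By \eqref{J}, the positive function $J$ is eventually increasing. This contradicts $J\le E\to0$.
\end{proof}

\textbf{Blow-up analysis above the cone.} From now on, $U$ is the cone constructed in Section \ref{S4} with $k=N-1$ and $l=1$. The set $\mathcal P:=\{U>0\}$ is connected, and its closure contains the hyperplane $\{y=0\}$.

\begin{lemma}\label{sep}
The following statements hold.
\begin{enumerate}
\item Let $w\in C(\overline{B_1})$ be a solution in $B_1$ with $w>U$ on $\overline{\mathcal P}\cap\partial B_1$. Then $w(0)>0$.
\item Let $w\geq U$ be a solution in $\R^N$. Then either $w=U$ on $\overline{\mathcal P}$, or $w>U$ on $\overline{\mathcal P}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By compactness, $w\ge U(\cdot+Z)$ on $\partial B_1$ for all small $Z$. Choosing $Z\in\mathcal P$, we get $w(0)\ge U(Z)>0$ from (F4).

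(2) Near a point of $\mathcal P$ where $w=U$, both functions are smooth and have non-zero gradient. Their difference solves a linear uniformly elliptic equation there. By the strong maximum principle, either $w=U$ in $\mathcal P$ or $w>U$ in $\mathcal P$. Assume the latter, and let $X_0\in\partial\mathcal P\setminus\{0\}$.

Define $c_1>0$ by $(c_1\beta)^{p-1}(\sigma+1)=c_1^q$. For a smooth positive $v$ with non-zero gradient,
$$\Delta_p(c_1v^\beta)-(c_1v^\beta)^q=(c_1\beta)^{p-1}v^\sigma\,\mathcal F[v],\qquad\mathcal F[v]:=v\Delta_pv+(\sigma+1)(|\nabla v|^p-1).$$
By the proof of Theorem \ref{ThmA}, $U=c_1v_+^\beta$ near $X_0$, with $v$ analytic and $\nabla v\ne0$. By analyticity, $\mathcal F[v]=0$ in a full neighbourhood of $X_0$. In particular, $|\nabla v(X_0)|=1$.

Let $\psi:=v-|X-X_0|^2+\rho^2/2$. In $\overline{B_\rho(X_0)}$ we have $v,\psi=O(\rho)$ and $\nabla\psi=\nabla v+O(\rho)$, so
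$$\frac d{dt}\Big|_{t=0}\mathcal F[v+t\psi]=p(\sigma+1)+O(\rho).$$
Fix $\rho$ small. For small $t>0$, the function $U_t:=c_1(v+t\psi)_+^\beta$ is then a subsolution in $B_\rho(X_0)$.

On $\partial B_\rho(X_0)\cap\{v\le\rho^2/2\}$ we have $\psi\le0$, and thus $U_t\le U\le w$. On the compact set $\partial B_\rho(X_0)\cap\{v\ge\rho^2/2\}$ we have $U<w$, and thus $U_t\le w$ for small $t$. By (F4), $w(X_0)\ge U_t(X_0)>0$. This proves that $w>U$ on $\overline{\mathcal P}\setminus\{0\}$. Part (1) covers the origin.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{ThmD}}]
Fix two balls $B_{2\rho}(X_\pm)\subset B_1\cap\{U=0\}\cap\{\pm y>0\}$, and let $0<\eta<c_0\rho^\beta$. For $0<\varepsilon<\eta$, let $u_\varepsilon$ be the solution in $B_1$ with boundary values $U+\varepsilon$. By (F4) and Lemma \ref{sep}(1),
$$U\le u_\varepsilon\le U+\varepsilon,\qquad u_\varepsilon(0)>0.$$
Hence there is a largest $d_\varepsilon\in(0,1]$ such that $\sup_{B_{d_\varepsilon}}(u_\varepsilon-U)\ge\eta d_\varepsilon^\beta$. Moreover, $d_\varepsilon\le(\varepsilon/\eta)^{1/\beta}\to0$ as $\varepsilon\to0$.

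By (F2) and the homogeneity of $U$, the functions $d_\varepsilon^{-\beta}u_\varepsilon(d_\varepsilon X)$ subconverge to an entire solution $W\ge U$ satisfying
\begin{equation}\label{W}
\sup_{B_1}(W-U)=\eta,\qquad\sup_{B_L}(W-U)\le\eta L^\beta\quad\text{for all }L\ge1.
\end{equation}
This gives the growth bound. Since $W\le\eta$ on $B_{2\rho}(X_\pm)$, Lemma \ref{growth}(2) shows that $W=0$ on $B_\rho(X_\pm)$.

Suppose that $W=U$ on $\overline{\mathcal P}$. Then $W$ and $\nabla W$ vanish on $\partial\mathcal P$, so $W-U=W\chi_{\{U=0\}}$ is itself an entire solution. It is non-trivial by \eqref{W}. As $\eta<c_0$, its growth bound contradicts Lemma \ref{growth}(2) on large balls.

By Lemma \ref{sep}(2), we conclude that $W>U$ on $\overline{\mathcal P}$. In particular, $W>0$ on the hyperplane $\{y=0\}$.
\end{proof}

\end{document}
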